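\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Range}{\mathrm{Range}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{The decay rate of the minority type in a system of\\ annihilating random walks on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study two types of random walks on $\Z^d$, started from Poisson fields of densities $a<b$, which annihilate in pairs when opposite types meet. For equal jump rates, Bramson and Lebowitz found the order of the logarithm of the minority density, but not the constant. Here we identify the constant for every $d\ge2$ and all positive jump rates: it is that of a single walk among a Poisson system of moving traps of density $b-a$. In the plane the density is $\exp\{-(\pi\rho(b-a)+o(1))\,t/\ln t\}$, where $\rho$ is the jump rate of the majority type. For $d=1$ we obtain the order for all positive rates, though not the constant. We also prove a large deviation bound on the number of survivors, and a non-asymptotic bound for equal rates.
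\end{abstract}

\section{Introduction}

The reaction $A+B\to\emptyset$ between diffusing particles is a classical example in which fluctuations invalidate mean-field kinetics \cite{OZ78,TW83}. Its rigorous theory begins with Bramson and Lebowitz \cite{BL88,BL91}, who assumed that both types move at the same rate. When the initial densities differ, the minority type dies out, and they determined the logarithm of its density up to multiplicative constants. In the physics literature the late stage is modelled by one $A$-particle in a field of independent $B$-particles \cite{BB02,BB03}. The asymptotics of that trapping problem are known \cite{DGRS12,PSSS13}. The aim of this paper is to show that, for $d\ge2$, the reduction gives the exact decay rate of the annihilating system. To our knowledge, even the existence of this rate had not been established in any dimension. Work on unequal jump rates has concentrated on equal densities or on an immobile type, see \cite{CRS18,JJLS23}.

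The model is as follows. Fix $0<a<b$ and $\kappa,\rho>0$. Each site of $\Z^d$ starts with independent Poisson numbers of $A$-particles and $B$-particles, with means $a$ and $b$. Every particle is given an independent \emph{free path} and an independent \emph{rank}, uniform on $[0,1]$. The free path is a simple symmetric random walk, with jump rate $\kappa$ for type $A$ and $\rho$ for type $B$, and the particle follows it as long as it lives. Whenever a site holds both types, the lowest-ranked $A$-particle and the lowest-ranked $B$-particle there die. This is repeated until at most one type is left. The ranks have no effect on the law of the occupation numbers, and the infinite system is the limit of finite ones \cite{CRS18}. We write $\alpha(t)$ for the expected number of $A$-particles alive at the origin at time $t$, and put
\[
\beta:=b-a,\qquad
g=g(t):=\begin{cases}\sqrt t,& d=1,\\ t/\ln t,& d=2,\\ t,& d\ge3.\end{cases}
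\]

\begin{theorem}[\cite{BL91}]\label{thm:BL}
Let $\kappa=\rho=1$. Put $\phi=(b-a)^2/b$ if $d=1$ and $\phi=b-a$ if $d\ge2$. There are constants $c_d,C_d\in(0,\infty)$ such that $e^{-C_d\phi g(t)}\le\alpha(t)\le e^{-c_d\phi g(t)}$ for all large $t$.
\end{theorem}

To describe the trapping problem, let $X$ and $Y$ be independent simple symmetric random walks from $0$ with jump rates $\kappa$ and $\rho$. Define
\begin{equation}\label{eq:Z}
R_{[s,t]}(X):=\E^Y\big[\,|\Range_{r\in[s,t]}(Y_r-X_r)|\,\big],\qquad
Z_t(\nu):=\E^X\big[e^{-\nu R_{[0,t]}(X)}\big].
\end{equation}
In a Poisson system of copies of $Y$ with density $\nu$, the number of walks that meet a given path $X$ during $[s,t]$ is Poisson with mean $\nu R_{[s,t]}(X)$. Thus $Z_t(\nu)$ is the annealed probability that $X$ avoids them all up to time $t$.

\begin{theorem}[{\cite[Thm.~1.1 and Cor.~2.1]{DGRS12}}]\label{thm:DGRS}
For each $\nu>0$, the limit
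\[
\Lambda_d(\nu):=-\lim_{t\to\infty}\frac{\ln Z_t(\nu)}{g(t)}
\]
exists in $(0,\infty)$, with $\Lambda_1(\nu)=\nu\sqrt{8\rho/\pi}$ and $\Lambda_2(\nu)=\nu\pi\rho$. Moreover, every path $f$ in $\Z^d$ with finitely many jumps satisfies
\begin{equation}\label{eq:pascal}
R_{[0,t]}(f)\ge R_{[0,t]}(0).
\end{equation}
\end{theorem}

By H\"older's inequality $\Lambda_d$ is concave, and so it is continuous on $(0,\infty)$. Inequality \eqref{eq:pascal} is called Pascal's principle and goes back to \cite{MOBC03}.

\begin{remark}
Our starting point is the method by which Athreya, Drewitz and Sun \cite{ADS17} proved that a walk conditioned to avoid moving traps on $\Z$ is subdiffusive. One freezes the path, expresses its cost through the expected range of $Y-X$, and uses Pascal's principle to bound this cost uniformly over paths. We apply it to many paths at once, and to traps that are no longer independent. For further results on the trapping problem see \cite{ADS19,ADS25}, and see \cite{J26} for inhomogeneous Poisson traps.
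\end{remark}

At late times the $B$-particles have density close to $\beta$, which suggests that $\alpha(t)$ behaves like $Z_t(\beta)$. However, survival is an event of probability $e^{-\Theta(g)}$. At a comparable cost, other $A$-particles might stay alive and shield the survivor. The question is whether they do.

\subsection{Main Results}

\subsubsection{Decay rate of the minority density}

\begin{theorem}\label{thm:main}
Let $0<a<b$ and $\kappa,\rho>0$. If $d\ge2$, then
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\frac{\ln\alpha(t)}{g(t)}=-\Lambda_d(b-a).
\end{equation}
In particular, for $d=2$,
\[
\alpha(t)=\exp\Big\{-\pi\rho\,(b-a)\,\frac{t}{\ln t}\,(1+o(1))\Big\}.
\]
If $d=1$, there are $c,C\in(0,\infty)$ such that $e^{-C\sqrt t}\le\alpha(t)\le e^{-c\sqrt t}$ for all large $t$.
\end{theorem}

\begin{remark}
For $\kappa\ne\rho$ we know of no earlier upper bound on $\alpha(t)$ of the correct order. The restriction $d\ge2$ in \eqref{eq:main} is necessary. Indeed, when $d=1$ and $a$ is close to $b$, the rate in Theorem \ref{thm:BL} is much smaller than $\Lambda_1(b-a)$. We do not determine the constant for $d=1$.
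\end{remark}

\subsubsection{Number of survivors}

The main step is to rule out shielding. It is convenient to do this on a torus. Given $t$, let $n$ be the power of $2$ in $[t^2,2t^2)$ and let $\T:=(\Z/n\Z)^d$. Denote by $N_s$ the total number of $A$-particles alive at time $s$ in the system on $\T$, and put
\[
s_0:=t/\sqrt{\ln t}.
\]

\begin{theorem}\label{thm:few}
Let $d\ge2$. For all $\delta,K>0$ and all large $t$,
\begin{equation}\label{eq:few}
\P\big(N_{s_0}>\delta g(t)\big)\le e^{-Kg(t)}.
\end{equation}
If $d=1$, then for each $\delta>0$ there is a $K>0$ such that \eqref{eq:few} holds for all large $t$.
\end{theorem}

\begin{remark}
The dimension enters through one comparison. Upsetting the balance between the two types in a box of side $\sqrt{s_0}$ has a logarithmic cost of order $s_0^{d/2}$, and this is much larger than $g(t)$ exactly when $d\ge2$. The proof runs over a sequence of scales with good and bad boxes, a scheme familiar from \cite{KS03}.
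\end{remark}

\subsubsection{A bound for equal jump rates}

\begin{theorem}\label{thm:equal}
For all $d\ge1$ and $t\ge0$ we have $\alpha(t)\ge aZ_t(b)$. If $\kappa=\rho$, then also
\begin{equation}\label{eq:equal}
\alpha(t)\le aZ_t\big((\sqrt b-\sqrt a)^2\big).
\end{equation}
\end{theorem}

\begin{remark}
For $d=1$ and $\kappa=\rho$, every limit point of $-\ln\alpha(t)/\sqrt{8\rho t/\pi}$ therefore lies between $(\sqrt b-\sqrt a)^2$ and $b$. The ratio of these bounds tends to $1$ as $a/b\to0$.
\end{remark}

The letters $c$ and $C$ stand for positive constants that may depend on $d,a,b,\kappa,\rho$ and on parameters already chosen, but never on $t$. Numbered constants keep their values. We write $|\cdot|$ for the supremum norm on $\Z^d$ and the induced distance on $\T$, as well as for cardinality.

\medskip\noindent
{\bf Layout:} Theorem \ref{thm:few} is proved in Section \ref{sec:few} and Theorem \ref{thm:equal} in Section \ref{sec:equal}. Section \ref{sec:main} contains the proof of Theorem \ref{thm:main}.

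\section{Proof of Theorem \ref{thm:few}}\label{sec:few}

Let $\eta_s(x)$ be the number of living $B$-particles minus the number of living $A$-particles at $x$ at time $s$. The two counts are then the positive and negative parts $\eta_s^+(x)$ and $\eta_s^-(x)$. We write $\eta_s(U)=\sum_{x\in U}\eta_s(x)$ and $\langle\theta,\eta_s\rangle=\sum_x\theta(x)\eta_s(x)$. The $\sigma$-field $\cF_s$ is generated by the ranks and the free paths up to time $s$. At any fixed time, the free paths of the two types form Poisson fields of densities $a$ and $b$, which dominate $\eta_s^-$ and $\eta_s^+$. Put $\hat\rho:=\kappa\vee\rho$.

We begin with a monotonicity property from \cite{CRS18}, whose short proof we include.

\begin{lemma}\label{lem:one}
Add one $B$-particle to a finite system, keeping all other free paths and ranks. At every time, the set of living particles changes by exactly one particle: there is either one more $B$-particle or one fewer $A$-particle. The location of this discrepancy makes nearest-neighbour jumps at rate at most $\hat\rho$. The same holds with the types exchanged.
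\end{lemma}

\begin{proof}
Suppose that sets $\mathcal A$ and $\mathcal B$ of particles are present at a site, and let $k=|\mathcal B|-|\mathcal A|$. The survivors are the $k$ highest-ranked members of $\mathcal B$ if $k\ge0$, and the $-k$ highest-ranked members of $\mathcal A$ otherwise. Now enlarge $\mathcal B$ by one particle, or reduce $\mathcal A$ by one. If $k\ge0$, the set of survivors gains one $B$-particle, and if $k<0$ it loses one $A$-particle. The first claim follows by induction over the jump times. The discrepancy moves only when the particle currently carrying it jumps.
\end{proof}

Let $\alpha_n(s)$ be the analogue of $\alpha(s)$ on $\T$. For large $t$,
\begin{equation}\label{eq:torus}
|\alpha_n(s)-\alpha(s)|\le e^{-n}\qquad\text{for all }s\le t.
\end{equation}
To see this, compare both systems with those started only from the particles in $[-n/4,n/4]^d$. By Lemma \ref{lem:one}, a further particle at $y$ changes the expected count at the origin by at most $\P(\mathrm{Poisson}(\hat\rho t)\ge|y|)\le(e\hat\rho t/|y|)^{|y|}$. The two restricted systems agree unless some particle makes $n/8$ jumps by time $t$. Since $n\ge t^2$, all these errors add up to $o(e^{-n})$.

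\emph{From now on all particle systems live on $\T$.} Annihilation conserves $\eta_s(\T)$, so $\E[\eta_s^+(x)]=\beta+\alpha_n(s)$. Let $p_\tau$ be the transition kernel of a $B$-particle. We use two standard consequences of the local limit theorem. The kernels of both types are at most $C\tau^{-d/2}$ for $1\le\tau\le n^2$. For each $\Gamma$ and all large $\tau$, we have $p_\tau(y)\ge c(\Gamma)\tau^{-d/2}$ when $|y|\le\Gamma\sqrt\tau$.

The next lemma is a local form of the conservation law. Let $D_s$ be the maximal displacement up to time $s$ of a walk with jump rate $\hat\rho$, so that $\E[D_s^k]\le C_ks^{k/2}$ for $s\ge1$. Define
\[
\omega_s(\theta):=\sum_{y\in\T}\E\Big[\max_{|z|\le D_s}|\theta(y+z)-\theta(y)|\Big].
\]
This is a translation invariant seminorm.

\begin{lemma}\label{lem:charge}
For every $\theta:\T\to[0,\frac12]$ and $s\ge0$,
\[
\ln\E\big[e^{-\langle\theta,\eta_s\rangle}\big]\le-\beta\|\theta\|_1+2(a+b)\big(\|\theta\|_\infty\|\theta\|_1+\omega_s(\theta)\big).
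\]
\end{lemma}

\begin{proof}
Freeze each dead particle at the site where it died. The two members of a dead pair then cancel, so $\langle\theta,\eta_s\rangle$ is the signed sum of $\theta$ over all particles, living or dead. For a particle started at $y$, let $\Delta\le\frac12$ be the maximum of $|\theta(\cdot)-\theta(y)|$ along its free path up to time $s$. Its contribution to $-\langle\theta,\eta_s\rangle$ is at most $-\theta(y)+\Delta$ for type $B$, and at most $\theta(y)+\Delta$ for type $A$. The exponential formula for Poisson processes gives
\[
\ln\E\big[e^{-\langle\theta,\eta_s\rangle}\big]\le b\sum_y\E_y\big[e^{-\theta(y)+\Delta}-1\big]+a\sum_y\E_y\big[e^{\theta(y)+\Delta}-1\big].
\]
Now use $e^z-1\le z+z^2$ for $|z|\le1$, together with $(\theta(y)+\Delta)^2\le2\|\theta\|_\infty\theta(y)+\Delta$.
\end{proof}

For a power of two $\ell\le n$, partition $\T$ into cubes of side $\ell$, called $\ell$-boxes. The indicator of one such box $Q$ satisfies
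\[
\omega_s(1_Q)\le\E\big[(\ell+2D_s)^d-(\ell-2D_s)_+^d\big]\le C\ell^{d-1}\sqrt s\qquad\text{for }1\le s\le\ell^2.
\]
Put $\theta_0:=\beta/(32(a+b))$. By Lemma \ref{lem:charge} we can fix a power of two $M$, depending only on $d,a,b,\kappa,\rho$, such that for all $\ell\ge M$ and every union $U$ of $\ell$-boxes,
\begin{equation}\label{eq:boxes}
\ln\E\big[e^{-\theta_0\eta_s(U)}\big]\le-\tfrac78\beta\theta_0|U|\qquad\text{at time }s=\ell^2/M^2.
\end{equation}
We call an $\ell$-box \emph{rich} at a given time if it contains at least $\beta\ell^d/2$ living $B$-particles.

\begin{lemma}\label{lem:zero}
$\alpha(s)\to0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
Let $\ell$ be large and $s=\ell^2/M^2$. Follow the free paths of the particles alive at time $s$. Let $\zeta_A$ and $\zeta_B$ count those of each type that are at the origin at time $s+\ell^2$. These counts are independent given $\cF_s$.

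By \eqref{eq:boxes}, the $\ell$-box of the origin is rich at time $s$ with probability at least $1-e^{-c\ell^d}$. In that case $\P(\zeta_B\ge1\mid\cF_s)\ge c$. The count $\zeta_A$ has mean $\alpha_n(s)$ and is dominated by a Poisson variable of mean $a$, so $\P(\zeta_A\ge1)\ge\alpha_n(s)^2/(a+a^2)$.

If both counts are positive, then one of the counted particles has died during $(s,s+\ell^2]$. For either type, the expected number of such particles is $\alpha_n(s)-\alpha_n(s+\ell^2)$. Hence
\[
c\Big(\frac{\alpha_n(s)^2}{a+a^2}-e^{-c\ell^d}\Big)\le2\big(\alpha_n(s)-\alpha_n(s+\ell^2)\big).
\]
Let $n\to\infty$, using \eqref{eq:torus}, and then $\ell\to\infty$. Since $\alpha$ is non-increasing, the right-hand side tends to $0$.
\end{proof}

We need this smallness at the level of exponential moments.

\begin{lemma}\label{lem:sparse}
For each $\varepsilon>0$ there are $T,\theta_1>0$ such that, for all large $n$, all $s\ge T$ and all $U\subset\T$,
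\[
\ln\E\big[e^{\theta_1\eta_s^-(U)}\big]\le\tfrac12\varepsilon\theta_1|U|.
\]
\end{lemma}

\begin{proof}
Choose $T$ with $\alpha(T)<\varepsilon/8$. Below, $C_T$ denotes constants that may depend on $T$. We first show that, for $h\ge0$ with $\|h\|_\infty$ small in terms of $T$,
\begin{equation}\label{eq:conc}
\ln\E\big[e^{\langle h,\eta_T^-\rangle}\big]\le\big(\alpha_n(T)+C_T\|h\|_\infty\big)\|h\|_1 .
\end{equation}
Generate the initial configuration during an auxiliary time interval $[-1,0]$, by inserting particles at each site at rates $a$ and $b$. Then $(\eta_r)_{-1\le r\le T}$ is a Markov jump process. The martingale $m_r:=\E[\langle h,\eta_T^-\rangle\mid\eta_r]$ starts from $\alpha_n(T)\|h\|_1$. Put
\[
\hat h(x):=\sum_y\P\big(\mathrm{Poisson}(\hat\rho T)\ge|y-x|\big)\,h(y),
\]
so that $\|\hat h\|_q\le C_T\|h\|_q$ for $q=1,\infty$. By Lemma \ref{lem:one}, an insertion at $x$ changes $m$ by at most $\hat h(x)$, and a jump from $x$ to $y$ changes it by at most $\hat h(x)+\hat h(y)$. The predictable quadratic variation $V$ of $m$ on $[-1,T]$ therefore satisfies
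\[
V\le(a+b)\sum_x\hat h(x)^2+\int_0^T\langle h',|\eta_r|\rangle\,{\rm d}r,\qquad
h'(x):=\frac{\hat\rho}{2d}\sum_{y\sim x}\big(\hat h(x)+\hat h(y)\big)^2.
\]
If $\|h\|_\infty$ is small, all jumps of $m$ are at most $\frac12$. As $e^z-1-z\le z^2$ for $|z|\le1$, the exponential supermartingale gives $\E[e^{2(m_T-m_{-1})-4V}]\le1$. By Cauchy--Schwarz,
\[
\E[e^{m_T-m_{-1}}]\le\E[e^{4V}]^{1/2}.
\]
Apply Jensen's inequality to the time integral in $V$, and dominate $|\eta_r|$ by a Poisson field of density $a+b$. This yields
\[
\ln\E[e^{4V}]\le(a+b)\sum_x\big(4\hat h(x)^2+e^{4Th'(x)}-1\big)\le C_T\|h\|_\infty\|h\|_1,
\]
which proves \eqref{eq:conc}.

Now let $s\ge T$ and $\theta_1\le1$. We may bound $\eta_s^-(U)$ by letting the $A$-particles alive at time $T$ move freely. This gives $\E[e^{\theta_1\eta_s^-(U)}\mid\cF_T]\le e^{\langle h,\eta_T^-\rangle}$ with $h(x)=2\theta_1\P^X(x+X_{s-T}\in U)$. Here $\|h\|_\infty\le2\theta_1$ and $\|h\|_1=2\theta_1|U|$. The lemma follows from \eqref{eq:conc} and \eqref{eq:torus} when $\theta_1$ is small.
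\end{proof}

Fix $\varepsilon\in(0,\beta/4]$, a scale $\ell$ and a time $s$. In each rich $\ell$-box, call the $\lceil\varepsilon\ell^d\rceil$ living $A$-particles of lowest rank \emph{regular}, or all of them if there are fewer. All other living $A$-particles are \emph{irregular}. The next two lemmas say that irregular particles are few and that regular particles die quickly. In both, $\ell$ is a power of two with $t^{1/10}\le\ell\le\sqrt t$, and $t$ is large.

\begin{lemma}\label{lem:irr}
There is a $c_1=c_1(\varepsilon)>0$ such that the number $I$ of irregular particles at time $s=\ell^2/M^2$ satisfies
\[
\P(I>x)\le e^{-c_1(x+\ell^d)}\qquad\text{for all }x\ge0.
\]
\end{lemma}

\begin{proof}
Summing over the $\ell$-boxes $Q$, put
\[
W_1:=\sum_Q\big(\eta_s^-(Q)-\varepsilon\ell^d\big)^+,\qquad W_2:=\sum_Q\big(\tfrac34\beta\ell^d-\eta_s(Q)\big)^+.
\]
A box that is not rich contributes at least $\beta\ell^d/4\ge\varepsilon\ell^d$ to $W_2$. Hence $I\le W_1+W_2$.

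If $W_1>x/2$, then $\eta_s^-(U)>\varepsilon|U|+x/2$ for some non-empty union $U$ of boxes. If $W_2>x/2$, then $\eta_s(U)<\frac34\beta|U|-x/2$ for some such $U$. By Lemma \ref{lem:sparse} and \eqref{eq:boxes}, for a given $U$ each of these events has probability at most $e^{-c(x+|U|)}$. Finally,
\[
\sum_{U\ne\emptyset}e^{-c|U|}\le(1+e^{-c\ell^d})^{n^d}-1\le\tfrac12e^{-c\ell^d/2},
\]
because $\ell\ge t^{1/10}$ and $n<2t^2$.
\end{proof}

\begin{lemma}\label{lem:kill}
For each $\psi\in(0,1)$ there is an $\varepsilon\in(0,\beta/4]$ such that, for every $s\ge0$ and every $\cF_s$-measurable integer $m\ge1\vee\psi N_s$,
\[
\P\big(\text{at least $m$ particles regular at time $s$ are alive at time }s+2\ell^2\ \big|\ \cF_s\big)\le2e^{-m/\psi}.
\]
\end{lemma}

\begin{proof}
We choose the constants in the following order. None of them depends on $\ell$.
\begin{enumerate}
\item Choose $q\in(0,1)$ with $2^{1+1/\psi}\sqrt q\le e^{-1/\psi}$.
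\item Choose an integer $\Gamma$ with $\P^X(|X_{\ell^2}|>\Gamma\ell)\le q/3$. There is then a $c_2>0$ such that $\sum_x\eta_s^+(x)p_{\ell^2}(y-x)\ge c_2$ for every $y$ within distance $(\Gamma+1)\ell$ of a rich box.
\item Choose $L$ with $R_{[0,L]}(0)-1\ge12/(c_2\psi)$.
\item Let $J_X$ and $J_Y$ be the numbers of jumps of $X$ and $Y$ up to time $L$. Choose an integer $J$ with $\P(J_X>J)\le q/3$ and $\E[1+J+J_Y;\,J_Y>J]\le1$.
\end{enumerate}
The constant $\varepsilon$ will be chosen last. Since $t$ is large, we may assume that $\ell\ge4J$, $\ell^2\ge L$ and $\varepsilon\ell^d\ge1$.

Condition on $\cF_s$, fix an ordered list of $m$ regular particles, and put $\sigma:=s+\ell^2$. Going through the list, call a particle \emph{exposed} if its free path
\begin{itemize}
\item is at time $\sigma$ within distance $\Gamma\ell$ of its position at time $s$,
\item makes at most $J$ jumps during $[\sigma,\sigma+L]$, and
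\item is at time $\sigma$ at distance more than $4J$ from every earlier exposed particle.
\end{itemize}
Suppose that the first condition holds. An earlier exposed particle can violate the third condition only if the two particles were within distance $(2\Gamma+1)\ell$ at time $s$. There are at most $2\varepsilon(4\Gamma+4)^d\ell^d$ such regular particles. Each of them excludes $(8J+1)^d$ sites, and each site is hit with probability at most $C\ell^{-d}$. Choose $\varepsilon$ so small that the total is at most $q/3$. Given the paths of the earlier particles, each particle then fails to be exposed with probability at most $q$. Consequently
\begin{equation}\label{eq:exposed}
\P(\text{fewer than $m/2$ particles are exposed}\mid\cF_s)\le2^mq^{m/2}.
\end{equation}

Now condition also on the free paths of the listed particles, and suppose that at least $m/2$ of them are exposed. Let $H$ count the $B$-particles alive at time $s$ whose free path, during $[\sigma,\sigma+L]$, makes at most $J$ jumps and meets the free path of an exposed particle. At time $\sigma$ such a $B$-particle is within distance $2J$ of the particle it meets, so it meets only one.

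Let $f$ be the path of an exposed particle on $[\sigma,\sigma+L]$, shifted to $[0,L]$ and lifted to $\Z^d$. Sum over the position of the $B$-particle at time $\sigma$. By the choice of $c_2$, the path $f$ contributes to the mean of $H$ at least
\[
c_2\,\E^Y\big[\,|\Range_{r\in[0,L]}(Y_r-f_r)|;\ J_Y\le J\big]\ \ge\ c_2\big(R_{[0,L]}(f)-1\big)\ \ge\ 12/\psi.
\]
The first inequality holds because the range has at most $1+J+J_Y$ points, and the second is Pascal's principle \eqref{eq:pascal}. Thus $H$ is a sum of independent Bernoulli variables with mean at least $6m/\psi$.

If all listed particles are alive at time $s+2\ell^2$, then every $B$-particle counted by $H$ has died after time $s$. Each such death uses up a different $A$-particle, so $H\le N_s\le m/\psi$. This has conditional probability at most
\[
e^{m/\psi}\,\E[e^{-H}]\le e^{m/\psi-3m/\psi}=e^{-2m/\psi}.
\]
There are at most $2^{N_s}\le2^{m/\psi}$ sets of $m$ regular particles. Together with \eqref{eq:exposed}, this bounds the probability in the lemma by $2^{m/\psi}(2^mq^{m/2}+e^{-2m/\psi})\le2e^{-m/\psi}$.
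\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:few}]
Let $\ell_0$ be the power of two in $[t^{1/10},2t^{1/10})$, and put
\[
\ell_k:=(2M)^k\ell_0,\qquad t_k:=\ell_k^2/M^2 .
\]
Then $t_{k+1}=4\ell_k^2\ge t_k+2\ell_k^2$. Let $k_*$ be the last $k$ with $t_k\le s_0$. We have $c\ln t\le k_*\le C\ln t$, with constants depending only on $M$. So we can choose $\psi\le\frac12$ such that $\psi^{k_*}n^d\to0$. If $d\ge2$, we also require $\psi\le\delta/(8K)$. Take $\varepsilon$ from Lemma \ref{lem:kill} and then $c_1$ from Lemma \ref{lem:irr}.

For $k<k_*$, apply both lemmas at scale $\ell_k$ and time $t_k$, with
\[
m=\lceil\psi\,(N_{t_k}\vee2Kg)\rceil,\qquad x=x_k:=(2Kg/c_1-\ell_k^d)^+ .
\]
Outside an event of probability $3e^{-2Kg}$, we obtain
\[
N_{t_{k+1}}\le\psi N_{t_k}+2\psi Kg+x_k .
\]
Also $N_{t_0}\le2an^d$ outside an event of probability $e^{-cn^d}$. For large $t$ all these exceptional probabilities add up to at most $e^{-Kg}$. Outside the exceptional events,
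\begin{equation}\label{eq:iter}
N_{s_0}\le N_{t_{k_*}}\le2an^d\psi^{k_*}+4\psi Kg+\sum_{j=1}^{k_*}\psi^{j-1}x_{k_*-j}.
\end{equation}

Let $d\ge2$. For each fixed $j$ we have $\ell_{k_*-j}^d\ge c(j)s_0^{d/2}\gg g$, so $x_{k_*-j}=0$ for large $t$. Since $x_k\le2Kg/c_1$ for all $k$, the sum in \eqref{eq:iter} is $o(g)$. Hence $N_{s_0}\le\delta g$ for large $t$.

If $d=1$, then $\psi$ and $c_1$ do not depend on $K$. The right-hand side of \eqref{eq:iter} is at most $1+(2+4/c_1)Kg$, and it suffices to take $K$ small.
\end{proof}

\section{Proof of Theorem \ref{thm:equal}}\label{sec:equal}

Add to the system on $\T$ a \emph{tagged} $A$-particle at the origin, with free path $X$ and an independent rank. Let $S_t$ be the event that it is alive at time $t$. The Mecke formula and translation invariance give
\begin{equation}\label{eq:palm}
\alpha_n(t)=a\,\P(S_t).
\end{equation}
As long as the tagged particle lives, it is itself the discrepancy in Lemma \ref{lem:one}. The other particles therefore evolve as they do without it. In the following two statements, ``alive'' and ``dead'' refer to the system without the tagged particle, which is independent of $X$.
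\begin{itemize}
\item[(T1)] On $S_t$, a $B$-particle whose free path meets $X$ at a time $s\le t$ is dead at time $s$.
\item[(T2)] If the tagged particle dies at time $s$, then the free path of some $B$-particle that is alive at all earlier times meets $X$ at time $s$.
\end{itemize}
Write $R^\T_{[s,t]}(X)$ for the expected range in \eqref{eq:Z} computed on $\T$. It equals $\sum_y\P^Y_y(Y\text{ meets }X\text{ during }[s,t])$, and it is at most $R_{[s,t]}(X)$.

\begin{proof}[Proof of Theorem \ref{thm:equal}]
We fix $t$, work on a torus of side $n$, and let $n\to\infty$ at the end. By (T2), $S_t$ occurs if no free $B$-path meets $X$ during $[0,t]$. Thus $\P(S_t)\ge Z_t(b)$, which gives the lower bound.

Now let $\kappa=\rho$ and condition on $X$. For each untagged particle $i$, let $U_s^i$ be the conditional probability, given $\cF_s$, that its free path meets $X$ during $[0,t]$. Put $\gamma:=\sqrt{a/b}$ and
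\[
v(u):=1-(1-\gamma)u,\qquad w(u):=1+(\gamma^{-1}-1)u .
\]
For $u\in[0,1]$ we have
\begin{equation}\label{eq:vw}
v(u)w(u)=1+\gamma^{-1}(1-\gamma)^2u(1-u)\ge1 .
\end{equation}
Consider the process
\[
\Pi_s:=1_{S_s}\prod_{i\text{ of type $B$, alive}}v(U_s^i)\prod_{j\text{ of type $A$, alive}}w(U_s^j).
\]
Given the initial configuration, the factors are independent martingales. So $\Pi$ evolves as a martingale between annihilations, and it drops to $0$ when the tagged particle dies.

Suppose that a $B$-particle $i$ and an $A$-particle $j$ annihilate at time $s$, while the tagged particle remains alive. By (T1), particle $i$ has not met $X$ before time $s$. The two particles are at the same site and have the same jump rate, so $U_s^j\ge U_s^i$. By \eqref{eq:vw}, removing their two factors does not increase $\Pi$. This also applies at time $0$. Hence $\Pi$ is a supermartingale, and $\Pi_0$ is at most the product over all initial particles.

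On $S_t$, every living $B$-particle has $U_t^i=0$, so $\Pi_t\ge1_{S_t}$. The exponential formula for Poisson processes now gives
\[
\P(S_t\mid X)\le\exp\big\{-\big(b(1-\gamma)-a(\gamma^{-1}-1)\big)R^\T_{[0,t]}(X)\big\}=\exp\big\{-(\sqrt b-\sqrt a)^2R^\T_{[0,t]}(X)\big\}.
\]
Average over $X$ and let $n\to\infty$, using \eqref{eq:palm} and \eqref{eq:torus}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We return to $n\in[t^2,2t^2)$. By \eqref{eq:torus} and \eqref{eq:palm}, it is enough to estimate $\P(S_t)$. Both bounds are obtained by counting the $B$-particles, alive at time $s_0$, that are headed for the tagged path.

\subsection{The hitting probability as a test function}

Put $s_1:=t/(\ln t)^{1/4}$ if $d\ge2$ and $s_1:=t/2$ if $d=1$, and let $\tau:=s_1-s_0$. Then
\begin{equation}\label{eq:scales}
s_0/\tau\to0,\qquad\text{and for $d\ge2$,}\quad g/\tau^{d/2}\to0\ \text{ and }\ s_1/t\to0.
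\end{equation}
Given $X$, let $H$ be the number of $B$-particles alive at time $s_0$ whose free path meets $X$ during $[s_1,t]$. Let $u(y)$ be the probability of such a meeting for a particle that is at $y$ at time $s_0$. Given $X$ and $\cF_{s_0}$, the variable $H$ is a sum of independent Bernoulli variables, with $\eta^+_{s_0}(y)$ of them having mean $u(y)$. The delay between $s_0$ and $s_1$ makes $u$ smooth, whatever $X$ does.

\begin{lemma}\label{lem:smooth}
For large $t$ and every path $X$,
\[
\|u\|_1=R^\T_{[s_1,t]}(X),\qquad\|u\|_\infty\le C\tau^{-d/2}\|u\|_1,\qquad\omega_{s_0}(u)\le C\sqrt{s_0/\tau}\,\|u\|_1 .
\]
If $X$ makes at most $t^{3/2}$ jumps up to time $t$, then $\|u\|_1\ge R_{[s_1,t]}(X)-1$.
\end{lemma}

\begin{proof}
We have $u=p_\tau*u_1$, where $u_1$ is the corresponding probability for a particle started at time $s_1$, and $\|u_1\|_1=R^\T_{[s_1,t]}(X)$. This gives the first two claims. For the third, it suffices to bound $\omega_{s_0}(p_\tau)$. We may do so on $\Z^d$, since periodization does not increase this seminorm. There $p_\tau$ is a product of $d$ copies of a symmetric unimodal kernel $\bar p$ on $\Z$, with $\bar p(0)\le C\tau^{-1/2}$. For every integer $D\ge0$, unimodality gives
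\[
\sum_y\max_{|z|\le D}p_\tau(y+z)=(1+2D\bar p(0))^d,\qquad
\sum_y\min_{|z|\le D}p_\tau(y+z)\ge(1-2D\bar p(0))_+^d .
\]
Subtract, set $D=D_{s_0}$, and use the moment bounds for $D_{s_0}$.

For the last claim, the ranges on $\T$ and on $\Z^d$ have the same size if $Y$ also makes at most $t^{3/2}$ jumps. The complementary event contributes at most $1$ to $R_{[s_1,t]}(X)$ when $t$ is large.
\end{proof}

\subsection{Lower bound}

For $d=1$, the lower bound follows from Theorems \ref{thm:equal} and \ref{thm:DGRS}. Let $d\ge2$. Fix $\nu>\beta$, and then $K$ with $\nu K>\Lambda_d(\nu)$.

Condition on $X$, and let $G$ be the event that no free $B$-path meets $X$ during $[0,s_1]$. By (T2), $G\cap\{H=0\}\subset S_t$. Moreover,
\[
\P(G\mid X)\ge e^{-bR_{[0,s_1]}(X)}.
\]
Conditioning a Poisson process to have no points in a set amounts to deleting its points in that set. By Lemma \ref{lem:one}, deleting $B$-particles can only shrink the set of $B$-particles alive at time $s_0$. Therefore $\P(H=0\mid G,X)\ge\P(H=0\mid X)$. Jensen's inequality gives
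\[
\P(H=0\mid X)=\E\Big[\prod_y(1-u(y))^{\eta^+_{s_0}(y)}\,\Big|\,X\Big]\ge\exp\Big\{(\beta+\alpha_n(s_0))\sum_y\ln(1-u(y))\Big\}.
\]
Here $\alpha_n(s_0)\to0$, by Lemma \ref{lem:zero} and \eqref{eq:torus}. On the event $\{R_{[s_1,t]}(X)\le Kg\}$ we have $\|u\|_\infty\to0$ uniformly, by Lemma \ref{lem:smooth} and \eqref{eq:scales}. On this event the last display is thus at least $e^{-\nu R_{[s_1,t]}(X)}$ for large $t$.

The quantities $R_{[0,s_1]}(X)$ and $R_{[s_1,t]}(X)$ depend on independent increments of $X$. Averaging over $X$, we obtain
\[
\P(S_t)\ge Z_{s_1}(b)\,\big(Z_{t-s_1}(\nu)-e^{-\nu Kg}\big).
\]
Since $g(s_1)=o(g(t))$ and $g(t-s_1)\sim g(t)$, Theorem \ref{thm:DGRS} yields
\[
\liminf_{t\to\infty}\frac{\ln\alpha(t)}{g(t)}\ge-\Lambda_d(\nu).
\]
Let $\nu\downarrow\beta$ and use the continuity of $\Lambda_d$.

\subsection{Upper bound}

By (T1), on $S_t$ each particle counted by $H$ dies after time $s_0$. Each of them takes with it a different $A$-particle that was alive at time $s_0$. Hence $S_t\subset\{H\le N_{s_0}\}$, and for every $\delta>0$,
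\begin{equation}\label{eq:split}
\P(S_t)\le\P(N_{s_0}>\delta g)+\P(H\le\delta g).
\end{equation}
The first term is controlled by Theorem \ref{thm:few}. For the second, fix $\lambda,K>0$ and put
\[
\theta:=(1-e^{-\lambda})\Big(1\wedge\frac{Kg}{\|u\|_1}\Big)\,u .
\]
Since $H$ is conditionally a sum of independent Bernoulli variables,
\[
\E[e^{-\lambda H}\mid X,\cF_{s_0}]\le e^{-(1-e^{-\lambda})\langle u,\eta^+_{s_0}\rangle}\le e^{-\langle\theta,\eta_{s_0}\rangle}.
\]
By Lemma \ref{lem:smooth}, $\|\theta\|_\infty\le CKg\tau^{-d/2}$. Provided that this is at most $\frac12$, Lemma \ref{lem:charge} gives
\begin{equation}\label{eq:H}
\P(H\le\delta g\mid X)\le\exp\Big\{\lambda\delta g-\Big(\beta-\frac{CKg}{\tau^{d/2}}-C\sqrt{\frac{s_0}{\tau}}\Big)(1-e^{-\lambda})\big(\|u\|_1\wedge Kg\big)\Big\}.
\end{equation}
Here $C$ does not depend on $X$, $K$ or $\lambda$. We also note that $X$ makes more than $t^{3/2}$ jumps with probability at most $e^{-t^{3/2}}$ for large $t$.

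\medskip\noindent
\emph{Case 1: $d\ge2$.} Fix $\nu<\beta$ and choose $\lambda$ with $\beta(1-e^{-\lambda})>\nu$. By \eqref{eq:scales}, both error terms in \eqref{eq:H} tend to $0$, for every fixed $K$. Average \eqref{eq:H} over $X$, using the last claim of Lemma \ref{lem:smooth}. With \eqref{eq:split} and Theorem \ref{thm:few}, this shows that for large $t$,
\[
\P(S_t)\le e^{-Kg}+e^{-t^{3/2}}+e^{\lambda\delta g}\big(e^{\nu}Z_{t-s_1}(\nu)+e^{-\nu Kg}\big).
\]
Take logarithms, divide by $g(t)$ and let $t\to\infty$. Then let $K\to\infty$ and $\delta\downarrow0$. By Theorem \ref{thm:DGRS},
\[
\limsup_{t\to\infty}\frac{\ln\alpha(t)}{g(t)}\le-\Lambda_d(\nu).
\]
Letting $\nu\uparrow\beta$ and combining this with the lower bound proves \eqref{eq:main}.

\medskip\noindent
\emph{Case 2: $d=1$.} Now $g/\sqrt\tau$ is bounded. If $X$ makes at most $t^{3/2}$ jumps, Lemma \ref{lem:smooth} and Pascal's principle give
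\[
\|u\|_1\ge R_{[0,t/2]}(0)-1\ge c\sqrt t.
\]
Take $\lambda=\ln2$. Choose $K$ so small that $\|u\|_1\ge Kg$, that $\|\theta\|_\infty\le\frac12$, and that the first bracket in \eqref{eq:H} is at least $\beta/2$ for large $t$. With $\delta=\beta K/8$, the right-hand side of \eqref{eq:H} is at most $e^{-\beta Kg/8}$. For this $\delta$, Theorem \ref{thm:few} bounds the first term in \eqref{eq:split} by $e^{-cg}$. Hence $\alpha(t)\le e^{-c\sqrt t}$ for large $t$, and the proof of Theorem \ref{thm:main} is complete. \qed

\begin{thebibliography}{MOBC03}

\bibitem[ADS17]{ADS17}
S. Athreya, A. Drewitz and R. Sun.
Subdiffusivity of a random walk among a Poisson system of moving traps on $\Z$.
{\em Math. Phys. Anal. Geom.} 20, 2017. arXiv:1603.01709.

\bibitem[ADS19]{ADS19}
S. Athreya, A. Drewitz and R. Sun.
Random walk among mobile/immobile traps: a short review.
In {\em Sojourns in Probability Theory and Statistical Physics III}, 1--22, Springer, 2019.

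\bibitem[ADS25]{ADS25}
S. Athreya, A. Drewitz and R. Sun.
An invariance principle for a random walk among moving traps via thermodynamic formalism.
arXiv:2401.10179.

\bibitem[BB02]{BB02}
A.J. Bray and R.A. Blythe.
Exact asymptotics for one-dimensional diffusion with mobile traps.
{\em Phys. Rev. Lett.} 89, 150601, 2002.

\bibitem[BB03]{BB03}
R.A. Blythe and A.J. Bray.
Survival probability of a diffusing particle in the presence of Poisson-distributed mobile traps.
{\em Phys. Rev. E} 67, 041101, 2003.

\bibitem[BL88]{BL88}
M. Bramson and J.L. Lebowitz.
Asymptotic behavior of densities in diffusion-dominated annihilation reactions.
{\em Phys. Rev. Lett.} 61, 2397--2400, 1988.

\bibitem[BL91]{BL91}
M. Bramson and J.L. Lebowitz.
Asymptotic behavior of densities for two-particle annihilating random walks.
{\em J. Stat. Phys.} 62, 297--372, 1991.

\bibitem[CRS18]{CRS18}
M. Cabezas, L.T. Rolla and V. Sidoravicius.
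Recurrence and density decay for diffusion-limited annihilating systems.
{\em Probab. Theory Related Fields} 170, 587--615, 2018.

\bibitem[DGRS12]{DGRS12}
A. Drewitz, J. G\"artner, A.F. Ram\'irez and R. Sun.
Survival probability of a random walk among a Poisson system of moving traps.
In {\em Probability in Complex Physical Systems}, Springer Proc. Math. 11, 119--158, 2012.

\bibitem[J26]{J26}
P.R. Jain.
Annealed survival probability of random walk in an inhomogeneous Poisson environment of mobile traps.
arXiv:2609.04722, 2026.

\bibitem[JJLS23]{JJLS23}
T. Johnson, M. Junge, H. Lyu and D. Sivakoff.
Particle density in diffusion-limited annihilating systems.
{\em Ann. Probab.} 51, 2023.

\bibitem[KS03]{KS03}
H. Kesten and V. Sidoravicius.
Branching random walk with catalysts.
{\em Electron. J. Probab.} 8, no.~5, 2003.

\bibitem[MOBC03]{MOBC03}
M. Moreau, G. Oshanin, O. B\'enichou and M. Coppey.
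Pascal principle for diffusion-controlled trapping reactions.
{\em Phys. Rev. E} 67, 045104(R), 2003.

\bibitem[OZ78]{OZ78}
A.A. Ovchinnikov and Ya.B. Zeldovich.
Role of density fluctuations in bimolecular reaction kinetics.
{\em Chem. Phys.} 28, 215--218, 1978.

\bibitem[PSSS13]{PSSS13}
Y. Peres, A. Sinclair, P. Sousi and A. Stauffer.
Mobile geometric graphs: detection, coverage and percolation.
{\em Probab. Theory Related Fields} 156, 273--305, 2013.

\bibitem[TW83]{TW83}
D. Toussaint and F. Wilczek.
Particle--antiparticle annihilation in diffusive motion.
{\em J. Chem. Phys.} 78, 2642--2647, 1983.

\end{thebibliography}
\end{document}
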